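# The chromatic number of a random subgraph: the power conjecture for p ≤ 1/2, and Bukh's conjecture up to a factor 2^{log* d}

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ have chromatic number $k$, and let $G_p$ keep each edge independently with probability $p$. We prove $\mathbb E\chi(G_p)=\Omega(\sqrt{pk/\log k})$. This settles the power conjecture $\mathbb E\chi(G_p)\ge c_pk^p$ for every $p\le 1/2$; it was previously known when $1/p$ is an integer. We also prove Bukh's conjectured bound $\Omega(pk/\log k)$ up to a factor $2^{\log^*d-\log^*k}$, where $d$ is the colouring number of $G$. Bukh's conjecture therefore holds whenever $d$ is at most a fixed-height tower of exponentials in $k$.

## 1. Introduction

Throughout, $G=(V,E)$ has $n$ vertices and chromatic number $k\ge2$, and $0<p<1$. The colouring number $d$ is the least integer such that, in some ordering of $V$, every vertex has fewer than $d$ earlier neighbours. Thus $k\le d\le n$. We write $\log^*x$ for the number of applications of $\log_2$ needed to bring $x$ to at most $1$. Other logarithms are natural.

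Two conjectures describe how much of the chromatic number survives edge percolation.

**Bukh's conjecture** (see [4, Question 1] and [5, Problem 1.1]). For each $p$ there is $c_p>0$ such that $\mathbb E\chi(G_p)\ge c_p\,k/\log k$ for all $G$. Complete graphs show that this would be optimal.

**The power conjecture** (Berkowitz, Devlin, Lee, Reichard and Townley [4, Conjecture 1], refining a question of Shinkar [13]). For each $p$ there is $c_p>0$ such that $\mathbb E\chi(G_p)\ge c_p\,k^p$ for all $G$.

### Previous results

To my knowledge, the best general bounds are the following; see the account in [5].

* A product colouring gives $\mathbb E\chi(G_p)\ge k^{1/\lceil1/p\rceil}$ [13, 4, 5]. This proves the power conjecture when $1/p$ is an integer.
* The argument of Alon, Krivelevich and Sudakov [1] gives $\mathbb E\chi(G_p)=\Omega(pk/\log n)$.
* Shinkar [13] proved Bukh's bound for graphs with independence number $O(n/k)$, and Mohar and Wu [12] proved its analogue for the fractional chromatic number. A spectral bound appears in [4]. The parameters in these results can stay bounded while $k\to\infty$.

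### New results

Below, $c>0$ is an absolute constant.

**Theorem 1.** If $t$ is an integer and $\Pr[\chi(G_p)\le t]\ge2/3$, then
$$k\le 2t^2\left\lceil \frac2p\log\frac{64t}{p^2}\right\rceil .$$
Consequently, for every $G$ and $p$,
$$\mathbb E\chi(G_p)\ge c\sqrt{\frac{pk}{\log k}} .$$
In particular, the power conjecture holds for every $p\le1/2$.

For each fixed $p<1/2$, this raises the exponent from $1/\lceil1/p\rceil$ to $1/2-o(1)$. It also shows that $\mathbb E\chi(G_p)\to\infty$ once $p\gg(\log k)/k$, whereas the product bound needs $p\gg1/\log k$. Complete graphs show that $p\gg1/k$ is necessary.

**Theorem 2.** For every $G$ and $p$,
$$\mathbb E\chi(G_p)\ge c\,\frac{pk}{\log k}\;2^{-(\log^*d-\log^*k)} .$$

The bound of [1] gives Bukh's conjecture when $n\le k^{O(1)}$. Theorem 2 gives it, with no restriction on $n$, when $d\le2^k$, when $d\le2^{2^k}$, and so on for any fixed height.

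The main ingredient of Theorem 2 concerns set systems. A random set $A$ is *$q$-spread* if $\Pr[U\subseteq A]\le q^{|U|}$ for all $U$. A family is $q$-spread if some $q$-spread random set takes all its values in that family. An *up-set* is a family closed under taking supersets, and a *down-set* is one closed under taking subsets.

**Theorem 3.** There is an absolute constant $q_0>0$ with the following property. If $0<q\le q_0$ and $\mathcal A$ is a $q$-spread up-set on a finite set, then $\{A\cap A':A,A'\in\mathcal A\}$ is $\exp(-q^{-1/60})$-spread.

Intersecting two independent samples gives only $q^2$. The spread lemma [2, 8] gives two disjoint members when $1/q$ is at least a large constant times the logarithm of the set sizes. Theorem 3 has no dependence on sizes.

The method also applies to the dichromatic number $\vec\chi$, the least number of acyclic sets partitioning a digraph. Erdős and Neumann-Lara [6] conjectured that graphs of large chromatic number have orientations of large dichromatic number. Mohar and Wu [11] proved the fractional version, and the standard first-moment argument gives $\Omega(k/\log n)$.

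**Theorem 4.** A uniformly random orientation $\vec G$ of $G$ satisfies
$$\mathbb E\vec\chi(\vec G)\ge c\,\frac{k}{\log k}\;2^{-(\log^*n-\log^*k)} .$$

**What is not proved.** I do not prove Bukh's conjecture for all graphs, the power conjecture for $p>1/2$, or the Erdős–Neumann-Lara conjecture. Theorems 2 and 4 show that counterexamples to any of them must outgrow every fixed-height tower in $k$.

### Origin of the method

The starting point is the streaming paper of Assadi, Sundaresan and Yazdanyar [3]. Their edge sampling lemma says that a proper colouring of a random edge sample leaves few monochromatic edges, and they remove those edges by taking products with further colourings. Their vertex sampling lemma colours a graph by covering it with colourable random vertex sets. Both arguments use a number of rounds that depends on $n$.

We apply their edge sampling estimate to every vertex subset. This shows that the defects of the colouring can be made *spread* (Section 3). We then pass from spread defects to random vertex sets, where two complementary samples cover the graph.

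The tools in Section 2 are variants of Li's solution of Talagrand's fractional convexity problem [10], which builds on Friedgut's spectral method [9], and of the thinning theorem of Fang and Wang [7]. I claim no novelty for that section, but prove the forms needed.

## 2. Tools on the Boolean cube

Let $\Omega$ be finite. Let $\Omega_\rho$ contain each element independently with probability $\rho$, and let $\mu_\rho$ be its law. Every $P:2^\Omega\to\mathbb R$ has a unique expansion
$$P(X)=\sum_{U\subseteq X}P_U,\qquad P_U=\sum_{X\subseteq U}(-1)^{|U\setminus X|}P(X).$$
If $0\le P\le1$, then $|P_U|\le2^{|U|}$. Put
$$\|P\|_q=\sum_{U\ne\emptyset}|P_U|\,q^{|U|}.$$

Define $P*Q$ by $(P*Q)_U=(-1)^{|U|}P_UQ_U$. Substituting the formula for the coefficients gives
$$
\begin{aligned}
(P*Q)(Z)&=\sum_{X,Y\subseteq Z}(-1)^{|X|+|Y|}P(X)Q(Y)\sum_{X\cup Y\subseteq U\subseteq Z}(-1)^{|U|}\\
&=(-1)^{|Z|}\sum_{X\cup Y=Z}(-1)^{|X|+|Y|}P(X)Q(Y).
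\end{aligned}
$$
Hence
$$(P*Q)(Z)\ne0\ \Longrightarrow\ Z=X\cup Y\text{ for some }X,Y\text{ with }P(X)Q(Y)\neq0. \tag{1}$$

**Lemma 5.** Let $\mathcal D$ be a nonempty down-set, let $0<\rho<1$, and put $\mu=\mu_\rho(\mathcal D)$. The function
$$P(X)=\Pr[X\cup\Omega_\rho\in\mathcal D]/\mu$$
takes values in $[0,1]$, vanishes outside $\mathcal D$, and satisfies $P(\emptyset)=1$. Moreover,
$$\sum_{U\neq\emptyset}P_U^2\Big(\frac\rho{1-\rho}\Big)^{|U|}=\frac1\mu-1 .$$

*Proof.* The first assertions hold because $\mathcal D$ is a down-set. Expand $1_{\mathcal D}=\sum_Uf_U\varphi_U$ in the orthonormal basis
$$\varphi_U(y)=\prod_{v\in U}\frac{y_v-\rho}{\sqrt{\rho(1-\rho)}}.$$
We have $\mathbb E\varphi_U(X\cup\Omega_\rho)=1[U\subseteq X]\,((1-\rho)/\rho)^{|U|/2}$. Therefore $P_U=f_U((1-\rho)/\rho)^{|U|/2}/\mu$. Parseval's identity gives $\sum_Uf_U^2=\mu$, and the formula follows. ∎

Call an up-set $\mathcal A$ **$q$-diffuse** if every $P$ that vanishes on $\mathcal A$ and has $P(\emptyset)=1$ satisfies $\|P\|_q\ge1$. This property persists when $q$ increases. A $q$-spread up-set is $q$-diffuse, since a spread member $A$ gives $0=\mathbb EP(A)\ge1-\|P\|_q$.

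**Lemma 6** (cf. [10]). Let $0<q<1$ and let $\mathcal A$ be $q$-diffuse. If $a,b\in(0,1)$ and $ab\ge q^2$, there is a coupling of $X\sim\mu_a$ and $Y\sim\mu_b$ in which $X\cup Y\in\mathcal A$ always. In particular, $\mathcal A$ is $2\sqrt q$-spread.

*Proof.* Suppose $\mathcal D,\mathcal D'$ are families such that $X\cup Y\notin\mathcal A$ for all $X\in\mathcal D$ and $Y\in\mathcal D'$. Put $\mu=\mu_a(\mathcal D)$ and $\mu'=\mu_b(\mathcal D')$. By the weighted form of Hall's theorem, it suffices to prove $\mu+\mu'\le1$.

We may assume that both families are nonempty. Since $\mathcal A$ is an up-set, we may also replace them by their down-closures. Take the corresponding functions $P,Q$ from Lemma 5. By (1), $P*Q$ vanishes on $\mathcal A$, so Cauchy–Schwarz gives
$$1\le\|P*Q\|_q\le\sqrt{(1/\mu-1)(1/\mu'-1)}.$$
This rearranges to $\mu+\mu'\le1$.

For the last assertion take $a=b=q$. Then
$$\Pr[U\subseteq X\cup Y]\le\sum_{U'\subseteq U}\min\{q^{|U'|},q^{|U\setminus U'|}\}\le(2\sqrt q)^{|U|}.\qquad∎$$

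**Lemma 7** (cf. [7]). Let $\alpha\in[0,1)^\Omega$ be a random vector such that
$$\mathbb E\prod_{v\in U}\frac{\alpha_v}{1-\alpha_v}\le1\qquad\text{for all }U\subseteq\Omega.$$
Given $\alpha$, let $X$ contain each $v$ independently with probability $\alpha_v$. Then $\Pr[X\in\mathcal D]\ge\mu_{1/2}(\mathcal D)$ for every down-set $\mathcal D$.

*Proof.* Assume $\mathcal D\neq\emptyset$ and take $P$ from Lemma 5 with $\rho=1/2$. Put $\xi_v=(1[v\in X]-\alpha_v)/(1-\alpha_v)$ and
$$H=\sum_UP_U\prod_{v\in U}\xi_v=\sum_ZP(Z)\prod_{v\in Z}\xi_v\prod_{v\notin Z}(1-\xi_v).$$
The two expressions agree because both are multilinear in $\xi$ and they agree on $\{0,1\}^\Omega$.

Since $\xi_v=1$ for $v\in X$, only sets $Z\supseteq X$ contribute to the second sum. Thus $H=0$ unless $X\in\mathcal D$.

Given $\alpha$, the $\xi_v$ are independent, with mean $0$ and variance $\alpha_v/(1-\alpha_v)$. So $\mathbb EH=1$ and $\mathbb EH^2\le\sum_UP_U^2=1/\mu_{1/2}(\mathcal D)$. Finally, $\Pr[H\ne0]\ge(\mathbb EH)^2/\mathbb EH^2$. ∎

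## 3. A spread edge sampling lemma

For a colouring $\sigma:V\to[t]$, not necessarily proper, let $M_\sigma$ be the spanning subgraph of $G$ formed by its monochromatic edges.

**Lemma 8.** Let $K$ be a positive integer and $0<q<1$. Suppose some random colouring $\tau:V\to[t]$ satisfies
$$\Pr\big[\,|E(M_\tau[U])|\ge Ks/2\,\big]\le(q^2/8)^s \tag{2}$$
for every nonempty $U\subseteq V$ and every integer $s\ge|U|$. Then there is a random pair $(\sigma,h)$, with $\sigma:V\to[t]$ and $h:V\to\{0,\dots,n\}$, such that:

* **(a)** in some ordering of $V$, each $v$ has fewer than $K(h(v)+1)$ earlier neighbours in $M_\sigma$;
* **(b)** for all nonnegative integers $(i_v)_{v\in V}$, we have $\Pr[h(v)\ge i_v\text{ for all }v]\le q^{\sum_vi_v}$.

*Proof.* Let $\Omega=V\times[n]$. For $J\subseteq\Omega$, let $U(J)$ be its projection to $V$. Call a nonempty $J$ a *$\sigma$-obstruction* if, for every $(v,i)\in J$, the vertex $v$ has at least $Ki$ neighbours in $M_\sigma[U(J)]$. A union of $\sigma$-obstructions is again a $\sigma$-obstruction.

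Let
$$g^\sigma(Z)=\prod_{J\text{ a }\sigma\text{-obstruction}}\big(1-1[J\subseteq Z]\big),$$
the indicator that $Z$ contains no $\sigma$-obstruction. Expanding the product shows that $g^\sigma_\emptyset=1$, and that $g^\sigma_J=0$ for every nonempty $J$ that is not a $\sigma$-obstruction.

If $J$ is a $\sigma$-obstruction, the degrees in $M_\sigma[U(J)]$ sum to at least $K|J|$. Hence (2), with $s=|J|$, gives
$$\mathbb E|g^\tau_J|\le2^{|J|}(q^2/8)^{|J|}=(q^2/4)^{|J|}.$$

Let $\mathcal A$ be the up-set of those $A\subseteq\Omega$ for which $g^\sigma(\Omega\setminus A)=1$ for some $\sigma:V\to[t]$. We claim that $\mathcal A$ is $(q^2/4)$-diffuse.

Let $P$ vanish on $\mathcal A$, with $P(\emptyset)=1$. If $X\cup Y=\Omega$ and $g^\tau(Y)=1$, then $X\in\mathcal A$. So (1) gives $(P*g^\tau)(\Omega)=0$. Separating the constant term and taking expectations,
$$1\le\sum_{J\ne\emptyset}|P_J|\,\mathbb E|g_J^\tau|\le\|P\|_{q^2/4}.$$
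This proves the claim.

By Lemma 6 there is a $q$-spread random set $A\in\mathcal A$. Choose $\sigma$ with $g^\sigma(\Omega\setminus A)=1$. Let $h(v)$ be the largest $i\in\{0,\dots,n\}$ such that $(v,1),\dots,(v,i)\in A$. Spreadness of $A$ gives (b).

For (a), we show that every nonempty $U\subseteq V$ contains a vertex $v$ of degree less than $K(h(v)+1)$ in $M_\sigma[U]$. Otherwise $h(v)+1\le n$ for all $v\in U$, and $\{(v,h(v)+1):v\in U\}$ is a $\sigma$-obstruction disjoint from $A$. Repeatedly removing such a vertex and placing it last gives the required ordering. ∎

**Corollary 9.** Suppose $\Pr[\chi(G_p)\le t]\ge1/2$. For every $0<q<1$, the conclusion of Lemma 8 holds with
$$K=\left\lceil\frac2p\log\frac{16t}{q^2}\right\rceil.$$

*Proof.* Condition on $\chi(G_p)\le t$, and let $\tau$ be a proper $t$-colouring of $G_p$. We use the union bound from the edge sampling lemma of [3], restricted to $U$.

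A fixed colouring of $U$ with at least $Ks/2$ monochromatic edges in $G[U]$ is proper on $G_p[U]$ with probability at most $e^{-pKs/2}$. The conditioning costs at most a factor $2$. So the probability in (2) is at most
$$2t^{|U|}e^{-pKs/2}\le(2te^{-pK/2})^s\le(q^2/8)^s.\qquad∎$$

## 4. Proof of Theorem 1

Apply Corollary 9 with $q=p/2$, so that $K=\lceil(2/p)\log(64t/p^2)\rceil$. Take $(\sigma,h)$ and an ordering as in Lemma 8.

Define $\psi:V\to[K]$ along this ordering, giving $v$ a value used least often on its earlier $M_\sigma$-neighbours. Let $F_v$ be the set of edges from $v$ to earlier vertices that agree with $v$ in both $\sigma$ and $\psi$. By (a), $|F_v|\le h(v)$. The sets $F_v$ are pairwise disjoint.

Let $S$ be a fresh, independent copy of $G_p$, and put
$$X=\{v:F_v\not\subseteq E(S)\}.$$
Every edge of $G-X$ that is monochromatic under both $\sigma$ and $\psi$ lies in $S$. Taking the product of $\sigma$, $\psi$ and an optimal colouring of $S$, we get
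$$\Pr[\chi(G-X)\le t^2K]\ge2/3. \tag{3}$$

Given the sets $F_v$, the events $v\in X$ are independent and have probabilities $\alpha_v=1-p^{|F_v|}$. Also,
$$\frac{\alpha_v}{1-\alpha_v}=p^{-|F_v|}-1\le\sum_{i\ge1}p^{-i}\,1[h(v)\ge i].$$
By (b), for every $U\subseteq V$,
$$\mathbb E\prod_{v\in U}\frac{\alpha_v}{1-\alpha_v}\le\Big(\sum_{i\ge1}(q/p)^i\Big)^{|U|}=1.$$

Apply Lemma 7 to the down-set $\mathcal D=\{Y:\chi(G-Y)>t^2K\}$. Together with (3), it gives $\mu_{1/2}(\mathcal D)\le1/3$. Hence there is a set $Y$ such that neither $Y$ nor $V\setminus Y$ lies in $\mathcal D$. Colouring the two parts with disjoint palettes gives $k\le2t^2K$.

For the expectation bound we may assume $p\ge1/k$, since $\chi(G_p)\ge1$. Put $t=\lfloor3\,\mathbb E\chi(G_p)\rfloor\le3k$. Markov's inequality gives $\Pr[\chi(G_p)\le t]\ge2/3$. Therefore $k=O(t^2\log k/p)$, as required.

For fixed $p<1/2$, the resulting bound is at least $c_pk^p$ for all $k$. The case $p=1/2$ is the known product bound. ∎

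## 5. Proof of Theorem 3

We first prove a hypercontractive inequality, by the usual reduction to one coordinate.

**Lemma 10.** Let $r>0$ be sufficiently small and put $\ell=1/r$. Let $X\sim\mu_{r^6}$, and obtain $W\sim\mu_r$ by adding to $X$ an independent product-random set. Then every $\phi:2^\Omega\to[0,\infty)$ satisfies
$$\big\|\mathbb E[\phi(X)\mid W]\big\|_{L^\ell}\le\|\phi(X)\|_{L^{3/2}}.$$

*Proof.* Write $T\phi=\mathbb E[\phi(X)\mid W]$. First suppose $|\Omega|=1$, and let $x,w\in\{0,1\}$ be the indicators of $X,W$. After scaling, we may assume $\phi=1+z(x-r^6)$. Since $\mathbb E[x\mid w]=r^5w$,
$$T\phi=1+zr^5(w-r)\ge0.$$

Put $y=|z|r^5$ and $\gamma(u)=\min\{u^2,|u|^{3/2}\}$. We claim that $\|T\phi\|_{L^\ell}^{3/2}\le1+3\ell\gamma(y)$. There are two cases.

* If $\ell y^2\le1$, then $1+u\le e^u$ and Hoeffding's lemma give $\mathbb E(T\phi)^\ell\le e^{\ell^2y^2/8}$. So $\|T\phi\|_{L^\ell}^{3/2}\le e^{3\ell y^2/16}\le1+\ell y^2$, and here $\gamma(y)=y^2$.
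* If $\ell y^2>1$, use $T\phi\le1+y$. For $y\le1$ we have $(1+y)^{3/2}\le1+3y\le1+3\ell y^2$. For $y>1$ we have $(1+y)^{3/2}\le3y^{3/2}$.

This proves the claim. Since $\gamma(y)\le r^{15/2}\gamma(z)$, we obtain
$$\|T\phi\|_{L^\ell}^{3/2}\le1+3r^{13/2}\gamma(z).$$

On the other hand, there is an absolute $c_0>0$ such that
$$(1+u)^{3/2}\ge1+\tfrac32u+c_0\gamma(u)\qquad(u\ge-1).$$
Indeed, the ratio of $(1+u)^{3/2}-1-\frac32u$ to $\gamma(u)$ is positive and continuous for $u\neq0$, and has positive limits at $0$ and $\infty$. Take $u=z(x-r^6)$ and average, keeping only the contribution of $x=1$ to the last term. This gives
$$\mathbb E\phi^{3/2}\ge1+c_0r^6\gamma(z)/4.$$
For small $r$ we have $3r^{13/2}\le c_0r^6/4$, which proves the one-coordinate case.

In general, split the coordinates into two groups and write $T=T_1T_2$. Induction and Minkowski's integral inequality, which applies because $\ell\ge3/2$, give
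$$\|T_1T_2\phi\|_{L^\ell}\le\big\|\,\|T_2\phi\|_{L^{3/2}(x_1)}\big\|_{L^\ell(w_2)}\le\big\|\,\|T_2\phi\|_{L^\ell(w_2)}\big\|_{L^{3/2}(x_1)}\le\|\phi\|_{L^{3/2}}.\qquad∎$$

The next lemma is the main step. It improves the diffuseness parameter by a power. The cost is one independent random set and two exceptional sets, and the exceptional sets need only be typical at an exponentially small density.

**Lemma 11.** Let $r>0$ be sufficiently small and let $\mathcal A$ be $r^{30}$-diffuse. Let $\mathcal E$ be a down-set with $\mu_\eta(\mathcal E)\ge1/2$, where $e^{-1/r}\le\eta<1$. For $W\subseteq\Omega$, define the up-set
$$\mathcal A_W=\{Z:\ Z\cup W\cup R\cup R'\in\mathcal A\text{ for some }R,R'\in\mathcal E\}.$$
If $W\sim\mu_r$, then $\mathcal A_W$ is $r^{33}$-diffuse with probability at least $1-r$.

*Proof.* By Lemma 6, couple $X\sim\mu_{r^6}$ and $Y\sim\mu_{r^{54}}$ so that $X\cup Y\in\mathcal A$. Obtain $W\sim\mu_r$ by adding to $X$ a product-random set independent of $(X,Y)$. Then $W\cup Y\in\mathcal A$.

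Let $\pi_U=\Pr[U\subseteq Y\mid W]$. Then $\pi_U=\mathbb E[\phi_U(X)\mid W]$, where $\phi_U(X)=\Pr[U\subseteq Y\mid X]\in[0,1]$. With $\ell=1/r$, Lemma 10 gives
$$\|\pi_U\|_{L^\ell}\le(\mathbb E\phi_U)^{2/3}=r^{36|U|}. \tag{4}$$

Call $W$ *bad* if $\mathcal A_W$ is not $r^{33}$-diffuse. For bad $W$, choose $P^W$ vanishing on $\mathcal A_W$, with $P^W(\emptyset)=1$ and $\|P^W\|_{r^{33}}<1$. For other $W$, put $P^W=0$. Let $Q$ be the function of Lemma 5 for $\mathcal E$ and $\eta$. Then
$$Q_U^2\le4^{|U|},\qquad\sum_{U\ne\emptyset}Q_U^2\eta^{|U|}\le1. \tag{5}$$

If $Y=Z\cup R\cup R'$ with $R,R'\in\mathcal E$, then $Z\in\mathcal A_W$. Applying (1) twice, we find
$$0=((P^W*Q)*Q)(Y)=\sum_{U\subseteq Y}P_U^WQ_U^2.$$
The term $U=\emptyset$ is the indicator that $W$ is bad. Hence
$$\Pr[W\text{ is bad}]\le\sum_{U\ne\emptyset}Q_U^2\;\mathbb E\big[|P_U^W|\,\pi_U\big]. \tag{6}$$

Put $\theta=er^{36}$, and substitute into (6) the bound
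$$\pi_U\le\theta^{|U|}+\theta^{|U|}\big(\pi_U/\theta^{|U|}\big)^\ell.$$

By the first inequality in (5), the first term contributes at most
$$\mathbb E\sum_{U\neq\emptyset}|P_U^W|\,(4er^{36})^{|U|}\le4er^3\,\mathbb E\|P^W\|_{r^{33}}\le4er^3.$$

For the second term, we have $|P_U^W|\le r^{-33|U|}$, and (4) gives
$$\mathbb E\big(\pi_U/\theta^{|U|}\big)^\ell\le e^{-\ell|U|}\le\eta^{|U|}.$$
By the second inequality in (5), this term contributes at most
$$\sum_{U\neq\emptyset}Q_U^2\,(er^3)^{|U|}\eta^{|U|}\le er^3.$$

The total is at most $5er^3\le r$. ∎

**Proof of Theorem 3.** Write $q=r^{30}$, and set
$$\eta=e^{-1/r},\qquad r_i=r^{(1.1)^i},\qquad m=\left\lceil\frac{\log(1/r)}{\log1.1}\right\rceil,\qquad L=4m+4.$$
Then $r_{i+1}^{30}=r_i^{33}$. For small $r$, we also have $\sum_{i\ge0}r_i\le1/10$ and $r_m\le\eta$.

**Claim.** If $\mathcal E$ is a down-set with $\mu_\eta(\mathcal E)>1/2$, then there are $A,A'\in\mathcal A$ such that $A\cap A'$ is covered by $L$ members of $\mathcal E$.

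To prove this, take independent sets $W_i\sim\mu_{r_i}$ for $0\le i<m$. Put $\mathcal A_0=\mathcal A$ and $\mathcal A_{i+1}=(\mathcal A_i)_{W_i}$. The family $\mathcal A_0$ is $r_0^{30}$-diffuse, and $\eta\ge e^{-1/r_i}$ for all $i$. By Lemma 11, with probability at least $9/10$ the family $\mathcal A_m$ is $r_m^{30}$-diffuse, and hence $\eta$-diffuse.

In that event, apply Lemma 6 to $\mathcal A_m$ with $a=b=\eta$. Both coupled sets lie in $\mathcal E$ with positive probability, so $\mathcal A_m$ contains a union of two members of $\mathcal E$.

Call $W$ *good* if its union with some $2m+2$ members of $\mathcal E$ lies in $\mathcal A$. Unwinding the definitions, we have shown that $W_0\cup\dots\cup W_{m-1}$ is good with probability at least $9/10$. This union is product-random of density at most $1/10$, and the good sets form an up-set. So a uniformly random subset of $\Omega$ is good with probability at least $9/10$.

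Consequently, some $W$ and its complement are both good. Let $A,A'\in\mathcal A$ be the two resulting unions. Every element of $A\cap A'$ lies in one of the $L$ members of $\mathcal E$ that were used. This proves the Claim.

Now put $q'=6L\eta^{1/L}$. We show that $\{A\cap A':A,A'\in\mathcal A\}$ is $q'$-spread. Let $g_U\ge0$, for $U\neq\emptyset$, be any weights with $\sum_Ug_U(q')^{|U|}=1$. By the minimax theorem, it suffices to find $A,A'\in\mathcal A$ with $\sum_{U\subseteq A\cap A'}g_U\le1$.

Define
$$\Phi(R)=\sum_{U\ne\emptyset}g_U\,1\big[\,|U\cap R|\ge|U|/L\,\big],\qquad\mathcal E=\{R:\Phi(R)\le1/L\}.$$
Then $\mathcal E$ is a down-set, and
$$\mathbb E\Phi(\Omega_\eta)\le\sum_Ug_U(2\eta^{1/L})^{|U|}\le\frac1{3L}.$$
Markov's inequality gives $\mu_\eta(\mathcal E)\ge2/3$.

By the Claim, there are $A,A'\in\mathcal A$ and $R_1,\dots,R_L\in\mathcal E$ with $A\cap A'\subseteq R_1\cup\dots\cup R_L$. Each $U\subseteq A\cap A'$ has at least $|U|/L$ elements in some $R_j$. Therefore
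$$\sum_{U\subseteq A\cap A'}g_U\le\sum_{j=1}^L\Phi(R_j)\le1.$$

Finally, $L=O(\log(1/r))$. So for small $r$,
$$q'=6Le^{-1/(rL)}\le\exp(-r^{-1/2})=\exp(-q^{-1/60}).\qquad∎$$

## 6. Proofs of Theorems 2 and 4

Consider the up-sets
$$\mathcal B(s)=\{B\subseteq V:\chi(G-B)\le s\}.$$
If $B,B'\in\mathcal B(s)$, then using two palettes shows that $B\cap B'\in\mathcal B(2s)$. Define
$$x_0=\max\{k,\,120,\,q_0^{-1/120}\},\qquad x_{j+1}=2^{x_j}.$$
Then $\log^*x_j\ge\log^*k+j$.

**Lemma 12.** Suppose the conclusion of Lemma 8 holds with parameters $t$, $K$ and $q=x_0^{-120}$. Then $\mathcal B(2^jtK)$ is $x_j^{-120}$-spread for every $j\ge0$.

*Proof.* The set $B=\{v:h(v)\ge1\}$ is $q$-spread by (b). By (a), the graph $M_\sigma-B$ can be greedily coloured with $K$ colours. Taking the product with $\sigma$ shows that $B\in\mathcal B(tK)$. This is the case $j=0$.

If the statement holds for $j$, then Theorem 3 shows that $\mathcal B(2^{j+1}tK)$ is $\exp(-x_j^2)$-spread. Since $x_j\ge120$, we have $\exp(-x_j^2)\le x_{j+1}^{-120}$. ∎

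**Proof of Theorem 2.** We may assume $p\ge1/k$. Put $t=\lfloor3\,\mathbb E\chi(G_p)\rfloor\le3k$, so that $\Pr[\chi(G_p)\le t]\ge2/3$. By Corollary 9, Lemma 12 applies with $K=O((\log k)/p)$.

Let $j=\log^*d-\log^*k+3$. Then $x_{j-2}>d$, so
$$x_j^{120}\ge2^{120\cdot2^d}\ge d^d\ge p^{-d}.$$
Thus $\mathcal B(2^jtK)$ is $p^d$-spread.

Order $V$ so that each vertex has fewer than $d$ earlier neighbours. Let $T$ be the set of vertices all of whose edges to earlier vertices survive in $G_p$. The events $v\in T$ are independent, and each has probability at least $p^d$. Moreover, $G[T]\subseteq G_p$. Hence the down-set $\mathcal E=\{Y:\chi(G[Y])\le t\}$ satisfies
$$\mu_{p^d}(\mathcal E)\ge\Pr[T\in\mathcal E]\ge2/3.$$

Apply Lemma 6 to $\mathcal B(2^jtK)$ with $a=b=p^d$. With probability at least $1/3$, both coupled sets lie in $\mathcal E$. So there are $X,Y\in\mathcal E$ with $X\cup Y\in\mathcal B(2^jtK)$. Therefore
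$$k\le2^jtK+2t=O\!\left(2^{\log^*d-\log^*k}\,\frac{t\log k}p\right).\qquad∎$$

**Proof of Theorem 4.** Put $t=\lfloor3\,\mathbb E\vec\chi(\vec G)\rfloor\le3k$. Condition on $\vec\chi(\vec G)\le t$, an event of probability at least $2/3$. Let $\tau$ be a $t$-colouring whose classes are acyclic. We verify (2) for a suitable even $K$.

An acyclic orientation is determined by its out-degree sequence, because two distinct orientations with equal out-degrees differ on a set of edges containing a directed cycle. So a graph with at most $s$ vertices and exactly $Ks/2$ edges has at most
$$\binom{Ks/2+s}{s}\le\big(e(K/2+1)\big)^s$$
acyclic orientations.

For each colouring of $U$ with at least $Ks/2$ monochromatic edges, fix exactly $Ks/2$ of them. If this colouring equals $\tau|_U$, those edges are oriented acyclically. A union bound shows that the probability in (2) is at most
$$\big(2t\,e\,(K/2+1)\,2^{-K/2}\big)^s.$$
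Thus (2) holds for $q=x_0^{-120}$ and some $K=O(\log k)$.

Apply Lemmas 8 and 12 with $j=\log^*n-\log^*k+1$, so that $x_j>n$. An $x_j^{-120}$-spread subset of $V$ has expected size less than $1$, so it is empty with positive probability. Hence $\emptyset\in\mathcal B(2^jtK)$, which means $k\le2^jtK$. ∎
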